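\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Sk}[1]{\#^{#1}S^1\times S^2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lk}{\mathcal{L}}

\begin{document}

\title{Generalized Property R for links of small tunnel number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Generalized Property R Conjecture, with no stabilization, for all $n$-component links of tunnel number at most $n$. The main step is to show that every trisection determines its Kirby link up to handle slides alone.
\end{abstract}

\maketitle

The Generalized Property R Conjecture predicts that an $n$-component link in $S^3$ with a surgery to $\Sk{n}$ can be turned into an unlink by handle slides. We prove it when the tunnel number is at most $n$. For these links the conclusion was previously known only after adding a split unknot \cite{MSZ}. The proof follows Schirmer's method \cite{Schirmer} of compressing along the curves that two handlebodies share and applying Gabai's theorem \cite{Gabai} to the knot exterior that remains. The new ingredient is a lemma saying that the choice of shared curves does not affect the link, up to slides. It rests on the uniqueness theorem for Haken spheres of Freedman and Scharlemann \cite{FS}.

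Section 1 recalls how links and trisections are related and states the problem. Section 2 proves the lemma. Section 3 contains the main theorem and three further applications, and ends with a remark on the next tunnel number.

\section{R-links and trisections}

Manifolds are smooth and orientable, and $\Sk{0}$ means $S^3$. If $L$ is a framed link in a $3$-manifold $Y$, then $N(L)$ is a regular neighborhood of $L$ and $Y_L$ is the result of surgery. We write $L\sim L'$ if $L$ and $L'$ are related by isotopies and handle slides in $Y$. No components may be added or deleted.

\begin{definition}
An {\em R-link} is an $n$-component framed link $L\subset S^3$ with $S^3_L\cong\Sk{n}$. It is {\em slide trivial} if it is slide equivalent to the $0$-framed unlink. It is {\em stably slide trivial} if its split union with some $0$-framed unlink is slide trivial.
\end{definition}

\begin{theorem}\cite{Gabai}\label{thm:gabai}
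If a Dehn surgery on a knot $K\subset S^3$ yields $S^1\times S^2$, then $K$ is the unknot and the slope is $0$.
\end{theorem}

The proposed extension to links is Problem 1.82 in Kirby's list \cite{Kirby}.

\begin{conjecture}[Generalized Property R]\label{conj}
Every R-link is slide trivial.
\end{conjecture}

The conjecture is open; see \cite{LOZ} for a recent account. The distinction between slide triviality and its stable form parallels the distinction between the Andrews--Curtis conjecture and its stable form. No general way of removing the extra unknots is known.

The {\em tunnel number} $t(L)$ is the least number of arcs that must be attached to $L$ to obtain a graph whose exterior is a handlebody. Such a graph is connected, so $t(L)\geq n-1$. Conjecture \ref{conj} is known in the extreme case $t(L)=n-1$ \cite{GST,Williams,MSZ}, and for two-component links with an unknotted component \cite{GST}. For the next tunnel number, Meier, Schirmer and Zupan proved the stable statement.

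\begin{theorem}\cite{MSZ}\label{thm:MSZstable}
An $n$-component R-link with $t(L)\leq n$ is stably slide trivial.
\end{theorem}

More recently, Diao \cite{Diao} proved stable triviality for an infinite family of the proposed counterexamples, and removed the stabilization for one member of the family. The same paper reports stable triviality for two-component R-links of h-genus three, a condition weaker than tunnel number two.

Theorem \ref{thm:MSZstable} comes from the theory of trisections \cite{GK}. A trisection of a closed $4$-manifold is determined by its three $3$-dimensional handlebodies, and we work only with these.

\begin{definition}
A {\em $(g;k_1,k_2,k_3)$-tripod} $\T=(H_\alpha,H_\beta,H_\gamma)$ consists of three handlebodies with a common genus $g$ boundary $\Sigma$, such that
$$H_\alpha\cup H_\beta\cong\Sk{k_1},\qquad H_\beta\cup H_\gamma\cong\Sk{k_2},\qquad H_\gamma\cup H_\alpha\cong\Sk{k_3}.$$
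It is {\em standard} if it is a connected sum of genus one tripods. A {\em $2$-stabilization} is a connected sum with the $(1;0,1,0)$-tripod, and a {\em $3$-stabilization} is a connected sum with the $(1;0,0,1)$-tripod.
\end{definition}

A {\em defining set} for a genus $g$ handlebody is a union of $g$ disjoint curves in its boundary which bound disks in the handlebody and have connected complement. Each pair of handlebodies in a tripod is described by Waldhausen's theorem.

\begin{theorem}\cite{Waldhausen}\label{thm:wald}
In a genus $g$ Heegaard splitting of $\Sk{k}$, the handlebodies have defining sets $c\cup\beta$ and $c\cup\gamma$, where $c$ has $k$ components and $|\beta_i\cap\gamma_j|=\delta_{ij}$ for $1\leq i,j\leq g-k$.
\end{theorem}

Links give rise to tripods as follows \cite{Schirmer,MSZ,MZ}. Let $L$ be an $n$-component framed link in $Y=\Sk{k_1}$ with $Y_L\cong\Sk{k_3}$. Call a Heegaard surface $\Sigma$ of $Y=H_\alpha\cup H_\beta$ {\em admissible} for $L$ if $L\subset H_\beta$ and $\Sigma$ is also a Heegaard surface for the exterior of $L$. Then $H_\beta$ is obtained from $N(L)$ by attaching $1$-handles, and a system of $t$ tunnels gives an admissible surface of genus $g=t+1$. Put $H_\gamma=(H_\beta)_L$.

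Choose $n-1$ of the $1$-handles which connect the components of $L$, and let $c$ be the union of the belt circles of the other $g-n$. Let $\beta_i$ be a meridian and $\gamma_i$ a framing curve on $\partial N(L_i)$, both avoiding the $1$-handles. Then $c\cup\beta$ and $c\cup\gamma$ are defining sets for $H_\beta$ and $H_\gamma$ as in Theorem \ref{thm:wald}. Hence
$$\T(L,\Sigma)=(H_\alpha,H_\beta,H_\gamma)$$
is a $(g;k_1,g-n,k_3)$-tripod. We recover $L$ by pushing the curves $\gamma_i$ into $H_\beta$.

\begin{theorem}\cite{MZ}\label{thm:MZ}
Let $\Sigma$ be admissible for an R-link $L$. Then $L$ is stably slide trivial if and only if $\T(L,\Sigma)$ becomes standard after $2$- and $3$-stabilizations. If $L$ is slide trivial, then $2$-stabilizations suffice.
\end{theorem}

The second statement goes in only one direction, for the same reason that Theorem \ref{thm:MSZstable} is only stable. The tripod does not remember the curves $c$. A standard diagram will usually exhibit different shared curves, and the slides leading to it may pass the curves $c$ over the curves $\gamma_i$. Such a move makes sense for the link only after $c$ has been added to it as a split unlink.

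\begin{question}\label{q}
Is every $n$-component R-link of tunnel number $n$ slide trivial? More generally, does the converse of the second statement in Theorem \ref{thm:MZ} hold?
\end{question}

We answer both parts affirmatively.\\

\noindent{\bf Theorem \ref{thm:main}.} {\em Every $n$-component R-link of tunnel number at most $n$ is slide trivial.}\\

\noindent{\bf Corollary \ref{cor:converse}.} {\em An R-link $L$ with admissible surface $\Sigma$ is slide trivial if and only if $\T(L,\Sigma)$ becomes standard after $2$-stabilizations.}\\

We also extend Theorem \ref{thm:main} to links in $\Sk{k}$, and to two-component R-links which lie in a genus three Heegaard surface and have the surface framing.

\section{A doubled curve lemma}

Throughout this section, $M=H_\beta\cup_\Sigma H_\gamma$ is a genus $g$ Heegaard splitting of $\Sk{k}$, and $n=g-k$. Our goal is Lemma \ref{lem:main}.

\begin{definition}
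A curve in $\Sigma$ is {\em doubled} if it bounds a disk in each of $H_\beta$ and $H_\gamma$. A {\em doubled system} is a union $c$ of $k$ disjoint doubled curves with connected complement. A {\em completion} of $c$ is a union $\gamma\subset\Sigma-c$ of $n$ curves such that $c\cup\gamma$ is a defining set for $H_\gamma$.
\end{definition}

Doubled systems exist by Theorem \ref{thm:wald}.

Suppose $X$ is a $3$-manifold with boundary $\Sigma$, and $\lambda\subset\Sigma$ is a union of disjoint curves. We write $\lambda^X$ for the link obtained by pushing $\lambda$ into $X$, with the surface framing. If $m\subset\Sigma$ is a union of disjoint curves, then $\Sigma_m$ is the closed surface obtained by cutting along $m$ and capping off with disks. If $m$ bounds disks in a handlebody $H$, then $H|m$ is the result of cutting $H$ along them, so that $\partial(H|m)=\Sigma_m$.

We need two elementary facts about slides.

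\begin{lemma}\label{lem:isotopy}
Let $J\cup J'$ and $J\cup J''$ be framed links in $Y$. If $J'$ and $J''$ are isotopic as framed links in $Y_J$, then $J\cup J'\sim J\cup J''$.
\end{lemma}

\begin{proof}
A generic isotopy crosses the cores of the surgery solid tori finitely many times. Each crossing is a handle slide over a component of $J$.
\end{proof}

\begin{lemma}\label{lem:compress}
Suppose that $m\subset\Sigma=\partial X$ bounds disjoint disks in $X$, and that $\lambda,\mu\subset\Sigma-m$. If $\lambda$ and $\mu$ are isotopic in $\Sigma_m$, then $\lambda^X$ and $\mu^X$ are isotopic framed links. If they are related by isotopies and curve slides in $\Sigma_m$, then $\lambda^X\sim\mu^X$.
\end{lemma}

\begin{proof}
Compress a parallel copy of $\Sigma$ along the given disks. This embeds $\Sigma_m$ in the interior of $X$ as a surface which contains both links and induces their framings. An isotopy of curves in this surface is an isotopy of framed links, and a curve slide is a handle slide.
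\end{proof}

Any two defining sets of a handlebody are related by curve slides \cite{Johannson}. The completions of a doubled system $c$ are defining sets of $H_\gamma|c$, and $c$ bounds disks in $H_\beta$. By Lemma \ref{lem:compress}, the slide class of $\gamma^{H_\beta}$ in $H_\beta$ is therefore the same for all completions $\gamma$ of $c$. Denote this class by $\Lk(c)$. We must show that it does not depend on $c$.

\begin{lemma}\label{lem:disjoint}
If $c$ and $c'$ are disjoint doubled systems, then $\Lk(c)=\Lk(c')$.
\end{lemma}

\begin{proof}
The class of a doubled curve lies in the intersection of the kernels of the maps from $H_1(\Sigma;\mathbb{Q})$ to $H_1(H_\beta;\mathbb{Q})$ and $H_1(H_\gamma;\mathbb{Q})$. This intersection is isomorphic to $H_2(M;\mathbb{Q})$, so it has dimension $k$. Hence $d=c\cup c'$ spans a subspace of dimension exactly $k$, and $H_\gamma|d$ is a union of handlebodies of total genus $n$.

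Choose defining sets for these handlebodies which avoid the capping disks, and let $\gamma\subset\Sigma-d$ be their union. Each of the $n$ curves of $\gamma$ has a dual curve in $\Sigma-d$ which misses the others. They are therefore homologically independent modulo the span of $d$. It follows that $\gamma$ is a completion of both $c$ and $c'$.
\end{proof}

\begin{definition}
An {\em eyeglass} consists of disjoint essential curves $a,b\subset\Sigma$, bounding disks in $H_\beta$ and $H_\gamma$ respectively, and an arc $s\subset\Sigma$ which joins them and is otherwise disjoint from them. The curves $a$ and $b$ are its {\em lenses}. They cobound a pair of pants $P\supset s$ with their band sum $\Delta$ along $s$. The associated {\em eyeglass twist} is a diffeomorphism $\eta$ of $M$ which preserves $H_\beta$ and $H_\gamma$. Its restriction to $\Sigma$ is the product of Dehn twists
$$(t_\Delta\, t_a^{-1}\, t_b^{-1})^{\pm1},$$
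which we take to be supported in the interior of $P$; see \cite{FS,Zupan}.
\end{definition}

In $\Sigma_a$ the twist $t_a$ is trivial and $\Delta$ is parallel to $b$. Thus $\eta$ induces a map of $\Sigma_a$ which is isotopic to the identity. The same holds for $\Sigma_b$. The next proof uses each of these facts once.

\begin{lemma}\label{lem:eyeglass}
Let $\eta$ be an eyeglass twist whose lenses are disjoint from a doubled system $c$. Then $\Lk(\eta(c))=\Lk(c)$.
\end{lemma}

\begin{proof}
Fix a collar $\Sigma\times[0,3]\subset H_\beta$ with $\Sigma=\Sigma\times\{0\}$. We first find a completion $\gamma=\gamma'\cup\gamma''$ of $c$ with the following properties:
\begin{itemize}
\item[(i)] $\gamma'$ is disjoint from $a$;
\item[(ii)] $\gamma''$ is disjoint from $b$;
\item[(iii)] $b$ bounds a disk in $X=(H_\beta)_J$, where $J=\gamma'\times\{2\}$ has the surface framing.
\end{itemize}

The curve $b$ bounds a disk in the handlebody $H_\gamma|c$. Suppose that $b$ is nonseparating in $\Sigma_c$. Then we take $\gamma'=b$ and extend it to a completion. Properties (i) and (ii) are immediate. For (iii), cap off $b\times[0,2]$ with a meridian disk of the surgery solid torus.

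Suppose instead that $b$ separates $\Sigma_c$, and let $F$ be the side which does not contain $a$. The disk bounded by $b$ cuts $H_\gamma|c$ into two handlebodies, either of which may be a ball. Choose defining sets for them which avoid $b$ and the capping disks. Let $\gamma'$ be the set in $F$, and let $\gamma''$ be the other. Again (i) and (ii) hold. Compressing $\Sigma\times\{2\}$ along the disks bounded by $c$ in $H_\beta$ gives a copy of $\Sigma_c$, and hence a copy of $F$, which contains $J$ and induces its framing. Surgery on $J$ turns this copy of $F$ into a disk with boundary $b\times\{2\}$. Adding $b\times[0,2]$ proves (iii).

Since $\eta$ preserves both handlebodies, $\eta(c)$ is a doubled system and $\eta(\gamma)$ is a completion of it. Disjoint curves may be pushed to different depths, so $\Lk(c)$ and $\Lk(\eta(c))$ are represented by
$$J\cup(\gamma''\times\{1\})\qquad\text{and}\qquad(\eta(\gamma')\times\{2\})\cup(\eta(\gamma'')\times\{1\}).$$

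By (i), $\gamma'$ and $\eta(\gamma')$ are isotopic in $\Sigma_a$. Apply Lemma \ref{lem:compress}, with $m=a$, to the smaller handlebody $H_\beta-(\Sigma\times[0,\tfrac32))$. It gives a framed isotopy from $\eta(\gamma')\times\{2\}$ to $J$ which does not disturb $\Sigma\times\{1\}$. So $\Lk(\eta(c))$ is represented by $J\cup(\eta(\gamma'')\times\{1\})$.

By (ii), $\gamma''$ and $\eta(\gamma'')$ are isotopic in $\Sigma_b$. By (iii), Lemma \ref{lem:compress} applies to $X$ with $m=b$. Thus $\gamma''\times\{1\}$ and $\eta(\gamma'')\times\{1\}$ are isotopic framed links in $(H_\beta)_J$. Lemma \ref{lem:isotopy} finishes the proof.
\end{proof}

Note that the arc $s$ was allowed to cross $c$ and $\gamma$ arbitrarily.

A union $E\subset M$ of disjoint essential spheres is {\em aligned} if it is transverse to $\Sigma$ and each sphere meets $\Sigma$ in a single circle. A {\em bubble} is a sphere which meets $\Sigma$ in one circle and bounds a ball containing a genus one summand of the splitting. A {\em bubble move} tubes one sphere of $E$ to a bubble disjoint from $E$, along an arc in $\Sigma$ whose interior misses $E$ and the bubble.

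The first part of the next theorem is Scharlemann's strong Haken theorem. The second is the main theorem of Freedman and Scharlemann. We state them only in the case we need.

\begin{theorem}\cite{Scharlemann,FS}\label{thm:FS}
\begin{enumerate}
\item Every union of disjoint essential spheres in $M$ is isotopic to an aligned one.
\item If two aligned unions of spheres are isotopic in $M$, then they are related by a sequence of moves of three kinds: isotopies through aligned unions, bubble moves, and eyeglass twists whose lenses are disjoint from the spheres at that stage.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:main}
The slide class $\Lk(c)$ in $H_\beta$ is the same for all doubled systems $c$.
\end{lemma}

\begin{proof}
Call a union of $k$ disjoint spheres in $M$ {\em complete} if its complement is connected. Equivalently, the spheres are independent in $H_2(M;\mathbb{Z}/2)$. Every doubled system has the form $E\cap\Sigma$ for an aligned complete union $E$. Conversely, if $E$ is aligned and complete, then $E\cap\Sigma$ is a doubled system. Indeed, its curves are homologically independent because $H_1(\Sigma)\to H_1(M)$ is onto.

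Given a complete union $E$, isotope it to be aligned and set $\Lk(E)=\Lk(E\cap\Sigma)$. To see that this is well defined, consider the moves in Theorem \ref{thm:FS}(2). An isotopy through aligned unions changes $E\cap\Sigma$ by an isotopy. A bubble move replaces $E\cap\Sigma$ by a doubled system which can be isotoped off it, so Lemma \ref{lem:disjoint} applies. An eyeglass twist is covered by Lemma \ref{lem:eyeglass}.

It remains to show that $\Lk(E)=\Lk(E')$ for any two complete unions. We make them transverse and induct on the number of circles in $E\cap E'$. If there are none, align $E\cup E'$ using Theorem \ref{thm:FS}(1), and apply Lemma \ref{lem:disjoint}.

Otherwise, choose a disk $D\subset E'$ which meets $E$ exactly in $\partial D$, and let $S$ be the sphere of $E$ containing $\partial D$. Compressing $S$ along $D$ gives two spheres, which we push off $E$. The sum of their classes is $[S]$. So one of them, together with a parallel copy of $E-S$, forms a complete union $E''$. This union is disjoint from $E$ and meets $E'$ in fewer circles. By induction, $\Lk(E)=\Lk(E'')=\Lk(E')$.
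\end{proof}

\section{The slide triviality of R-links with $t(L)\leq n$}

Let $\T=(H_\alpha,H_\beta,H_\gamma)$ be a tripod. Lemma \ref{lem:main}, applied to $H_\beta\cup H_\gamma$, assigns to it a well defined slide class $\Lk(\T)$ of framed links in $H_\alpha\cup H_\beta$. These are the attaching links of the $2$-handles in the Kirby diagrams associated to the trisection. The construction in Section 1 shows that
\begin{equation}\label{eq:L}
L\in\Lk(\T(L,\Sigma)).
\end{equation}

We use two classical facts about a compression body $C$ with $\partial_+C=\Sigma$ and no spheres in $\partial_-C$. A {\em minimal system} for $C$ is a union of curves in $\Sigma$ bounding disks which cut $C$ into $\partial_-C\times I$.

\begin{theorem}\cite{Bonahon,CG}\label{thm:CG}
Any two minimal systems for $C$ are related by curve slides. If $H$ is a handlebody with boundary $\Sigma$ and $\partial_-C$ is compressible in $H\cup_\Sigma C$, then some compressing disk is the union of a disk in $H$ and an annulus in $C$, and is disjoint from a minimal system.
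\end{theorem}

The following proposition is the part of Schirmer's classification \cite{Schirmer} that we need, and the proof is his argument.

\begin{proposition}\label{prop:unlink}
If $\T$ is an $(n+1;0,1,n)$-tripod, then $\Lk(\T)$ contains the $0$-framed unlink.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:wald}, $H_\alpha$ and $H_\gamma$ have defining sets $d\cup\alpha_0$ and $d\cup\gamma_0$, where $d$ has $n$ components. Let $C$ be the compression body obtained from $\Sigma\times I$ by attaching $2$-handles along $d$. Then $\partial_-C$ is a torus, and $H_\alpha$ and $H_\gamma$ are the Dehn fillings of $C$ along $\alpha_0$ and $\gamma_0$.

The corresponding fillings of $Z=H_\beta\cup_\Sigma C$ are $S^3$ and $S^1\times S^2$. By Theorem \ref{thm:gabai}, $Z$ is a solid torus with meridian $\gamma_0$. By Theorem \ref{thm:CG}, some meridian disk of $Z$ meets $\Sigma$ in a single curve $c'$ which bounds a disk in $H_\beta$ and is disjoint from a minimal system $d'$ for $C$.

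An annulus in $C$ joins $c'$ to $\gamma_0$. So $c'$ bounds a disk in $H_\gamma$, and $c'$ is essential in the torus $\Sigma_{d'}$. Thus $c'$ is a doubled system for $H_\beta\cup H_\gamma$, and $d'$ is a completion of it. The curves $d'$ bound disjoint disks in $C\subset H_\alpha$. Pushing them into $H_\beta$ therefore gives a $0$-framed unlink in $H_\alpha\cup H_\beta$.
\end{proof}

\begin{theorem}\label{thm:main}
Every $n$-component R-link of tunnel number at most $n$ is slide trivial.
\end{theorem}

\begin{proof}
After adding a trivial tunnel if necessary, we obtain an admissible surface $\Sigma$ of genus $n+1$. Then $\T(L,\Sigma)$ is an $(n+1;0,1,n)$-tripod. The single slide class $\Lk(\T(L,\Sigma))$ contains $L$ by \eqref{eq:L}, and contains the $0$-framed unlink by Proposition \ref{prop:unlink}.
\end{proof}

The tunnel number of a link is less than its bridge number. So Conjecture \ref{conj} holds in particular for $n$-component links with at most $n+1$ bridges.

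The same reasoning applies whenever the tripod is known to be standard. The classification theorem of \cite{MSZ} states that this is so if some $k_i\geq g-1$.

\begin{theorem}\label{thm:general}
Let $L$ be an $n$-component framed link in $\Sk{k}$ on which surgery yields $\Sk{l}$, and suppose that $t(L)\leq\max\{k,l\}$. Then $L$ is slide equivalent to a split union of $0$-framed unknots, $(\pm1)$-framed unknots, and circles $S^1\times\{\mathrm{pt}\}$ in distinct summands. If $l=k+n$, then $L$ is slide equivalent to the $0$-framed unlink.
\end{theorem}

\begin{proof}
Choose an admissible surface of genus $g=t(L)+1$. Then $\max\{k,l\}\geq g-1$, so $\T(L,\Sigma)$ is standard. Each genus one summand is described by three curves $\alpha,\beta,\gamma$ on a torus, any two of which are equal or meet once.

The summands with $\beta=\gamma$ provide a doubled system, and the $\gamma$ curves of the other summands complete it. Such a curve gives a $0$-framed unknot if $\alpha=\gamma$, a circle $S^1\times\{\mathrm{pt}\}$ if $\alpha=\beta$, and a $(\pm1)$-framed unknot otherwise. By Lemma \ref{lem:main} and \eqref{eq:L}, the resulting link is slide equivalent to $L$. Only the $0$-framed unknots raise the first Betti number, which proves the last claim.
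\end{proof}

Next we show that $\Lk(\T)$ is exactly the information in $\T$ that survives $2$-stabilization. There is no restriction on the genus or on the $4$-manifold. The ``if'' direction is the argument of \cite{GK,MZ}, and the ``only if'' direction is new.

\begin{theorem}\label{thm:dictionary}
Two tripods $\T$ and $\T'$ become diffeomorphic after $2$-stabilizations if and only if some diffeomorphism $H_\alpha\cup H_\beta\to H'_\alpha\cup H'_\beta$ carries $\Lk(\T)$ to $\Lk(\T')$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:main}, a diffeomorphism of tripods carries one slide class to the other. A $2$-stabilization adds one curve to a doubled system and leaves a completion unchanged, so it does not change the slide class. This proves the ``only if'' direction.

For the converse, apply Theorem \ref{thm:wald} to $H_\beta\cup H_\gamma$. It shows that every tripod has the form $\T(L,\Sigma)$. Any two admissible surfaces for a fixed link have a common stabilization, by the Reidemeister--Singer theorem for the link exterior. Stabilizing $\Sigma$ changes $\T(L,\Sigma)$ by a $2$-stabilization. So it suffices to show that links $L$ and $L'$ differing by one handle slide have a common tripod.

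Let $s$ be the core of the band used in the slide. The neighborhood $N(L\cup s)$ is obtained by attaching one $1$-handle to $N(L)$, and also by attaching one $1$-handle to $N(L')$. Extending $s$ to a tunnel system gives a surface $\Sigma$ which is admissible for both links. The slide takes place in $H_\beta$, so it does not change the result of surgery on $H_\beta$, relative to the boundary. Hence $\T(L,\Sigma)=\T(L',\Sigma)$.
\end{proof}

\begin{corollary}\label{cor:converse}
An R-link $L$ with admissible surface $\Sigma$ is slide trivial if and only if $\T(L,\Sigma)$ becomes standard after $2$-stabilizations.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{thm:MZ}. Conversely, suppose that some $2$-stabilization of $\T(L,\Sigma)$ is standard. By Theorem \ref{thm:dictionary}, its slide class still contains $L$. As in the proof of Theorem \ref{thm:general}, this class contains a split union of unknots. Their framings are $0$ because $S^3_L\cong\Sk{n}$.
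\end{proof}

A framed link of tunnel number two can be isotoped into a genus three Heegaard surface which induces its framing. For two components, this weaker property is enough.

\begin{theorem}\label{thm:surface}
Suppose that a two-component R-link $L$ lies in a genus three Heegaard surface $\Sigma$ of $S^3$, and that its framing is the surface framing. Then $L$ is slide trivial.
\end{theorem}

\begin{proof}
Write $S^3=H_1\cup_\Sigma H_2$, and let $H_i[L]$ be the result of attaching $2$-handles to $H_i$ along $L$. Then
$$S^3_L=H_1[L]\cup_F H_2[L],\qquad\text{where } F=\Sigma_L.$$
We use the following observation repeatedly.

\smallskip
$(*)$ {\em If one component of a two-component R-link bounds a disk inducing its framing after surgery on the other component, then the link is slide trivial.}
\smallskip

\noindent Indeed, by Lemma \ref{lem:isotopy} that component slides to a split $0$-framed unknot. The other component then has a surgery to $S^1\times S^2$, and Theorem \ref{thm:gabai} applies.

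Let $r\leq 2$ be the rank of the span of $L$ in $H_1(\Sigma)$. Then $F$ has $3-r$ components and total genus $3-r$. If $F$ is disconnected, each piece of $\Sigma$ cut along $L$ has some component of $L$ appearing exactly once in its boundary. If such a piece is planar, we cap off its other boundary curves with surgery disks and apply $(*)$. We may therefore assume that every component of $F$ is a torus.

The group $\pi_1(S^3_L)$ is free, so $F$ compresses to one side, say in $H_1[L]$. This manifold is the union of $H_1$ and a compression body having $L$ as a minimal system. By Theorem \ref{thm:CG}, after sliding $L$ in $\Sigma$ we find a curve $m\subset\Sigma-L$ which bounds a disk in $H_1$ and is essential in $F$. If $F$ is disconnected, cut the piece containing $m$ along $m$. The result is planar. We cap off the two copies of $m$ in $H_1$, and apply $(*)$ as before.

Suppose finally that $F$ is connected. Then $L\cup m$ is a defining set for a handlebody $H_\gamma$. Let $A$ be the closed manifold with genus two Heegaard splitting $(H_1|m)\cup(H_\gamma|m)$. The manifold $H_1[L]$ is the connected sum of $A$ and a solid torus with meridian $m$. Consequently
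$$H_1\cup H_\gamma\cong A\,\#\,(S^1\times S^2)\qquad\text{and}\qquad S^3_L\cong A\,\#\,(H_2\cup H_\gamma).$$
By uniqueness of prime decompositions, $A\cong\Sk{j}$ for some $j\leq2$.

If $j=0$, then $\T=(H_2,H_1,H_\gamma)$ is a $(3;0,1,2)$-tripod. The curve $m$ is a doubled system with completion $L$, so $L\in\Lk(\T)$. By Proposition \ref{prop:unlink}, $L$ is slide trivial.

If $j>0$, Theorem \ref{thm:wald} gives a defining set $\lambda$ for $H_\gamma|m$, one of whose curves bounds a disk in $H_1|m$. We may assume that $\lambda$ avoids the capping disks. Since $L$ is also a defining set for $H_\gamma|m$, Lemma \ref{lem:compress} gives $L\sim\lambda^{H_1}$. One component of $\lambda^{H_1}$ is a split $0$-framed unknot, and $(*)$ applies.
\end{proof}

Conjecture \ref{conj} remains open in general, and there is reason to think that the bound in Theorem \ref{thm:main} cannot be raised. Lemma \ref{lem:main} holds in every genus. When $t(L)=n+1$, however, the manifold $Z$ in Proposition \ref{prop:unlink} has genus two boundary, and Gabai's theorem no longer applies.

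Moreover, the two-component R-links of Gompf, Scharlemann and Thompson \cite{GST} have, after slides, admissible surfaces of genus four \cite{MZ}. Their tunnel number is then at most three. By \cite{GST}, slide triviality of these links would make the presentations
$$\langle x,y\mid xyx=yxy,\ x^{p+1}=y^p\rangle$$
Andrews--Curtis trivial, which is generally thought to be unlikely for $p\geq3$. Corollary \ref{cor:converse} shows that if the associated genus four trisections become standard after $2$-stabilizations, then these presentations can be trivialized without adding generators.

\section{Acknowledgements}

The method of compressing along shared curves, and the proof of Proposition \ref{prop:unlink}, are due to Schirmer \cite{Schirmer}. Its application to R-links is due to Meier, Schirmer and Zupan \cite{MSZ}, and the correspondence between stabilizations and moves on links was developed by Gay and Kirby \cite{GK} and Meier and Zupan \cite{MZ}. Section 2 depends essentially on the theorems of Scharlemann \cite{Scharlemann} and of Freedman and Scharlemann \cite{FS}.

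\end{document}
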